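\documentclass[aps,pre,onecolumn,11pt]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Theory of random matrices with convex level confinement:\\ level-shift approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ensembles of $n$ levels with logarithmic repulsion of arbitrary strength $\beta>0$ are studied under the single assumption that the confinement potential is convex. The potential may have corners and hard walls, may grow at any rate, and may depend on $n$ in any way. We prove that the spacings at every label in the bulk, and the spectrum seen from every energy in the bulk, follow the Wigner--Dyson ($\Sine$) law. No averaging over labels or energies is needed, and the unit of length is the one given by the mean-field equation. The error is $O((\ln n)^{-1/9})$ with a constant independent of the potential, and an example shows that it cannot decay faster than a power of $\ln n$. The proof couples the ensemble to a copy of itself with shifted labels.
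\end{abstract}

\maketitle

\section{Introduction}

Random-matrix theory is useful in physics because its local predictions are expected to be independent of the measure put on the matrices \cite{Mehta}. In an invariant ensemble this measure enters through a confinement potential $V$, and the ordered levels $x_1<\dots<x_n$ have the joint density
\begin{equation}
P(\{x\})=Z^{-1}e^{-\beta H},\qquad H=\sum_iV(x_i)-\sum_{i<j}\ln(x_j-x_i). \label{P}
\end{equation}
The values $\beta=1,2,4$ correspond to orthogonal, unitary and symplectic symmetry, and Eq.~(\ref{P}) defines a logarithmic gas for every $\beta>0$. For quadratic $V$ the rescaled bulk levels converge to a stationary point process called $\Sine$ \cite{VV}. The problem of universality is to find the potentials that lead to the same limit.

One line of work is based on orthogonal polynomials and concerns mainly $\beta=2$. Freilikher, Kanzieper and Yurkevich \cite{FKY} derived the sine kernel for even potentials of Freud and Erd\H{o}s type, which are subject to conditions on three derivatives and grow at least as $|x|^{\alpha}$ with $\alpha>1$. Riemann--Hilbert methods \cite{DKMVZ,MM} and estimates of Christoffel functions \cite{LL} later covered wide classes of fixed and varying weights. For a fixed weight and a fixed energy a very general criterion is known \cite{ELS}. For $V=|x|^\alpha$ the sine kernel holds at the origin if $\alpha\ge1$ and fails if $\alpha<1$ \cite{CKM}, so in this family universality ends exactly where convexity does.

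A second line deals with general $\beta$ and demands much more smoothness. Energy-averaged universality was proved for convex analytic potentials and then for regular potentials of class $C^4$ \cite{BEY}. In the latter class, and for $\beta\ge1$, it is known at a fixed label \cite{EY} and at a fixed energy \cite{LSY}. Changes of variables treat all $\beta>0$ for analytic or very smooth $V$ \cite{Shch,BFG}. For $|x|^\alpha$ with $\alpha\ge2$ there are a local law and a central limit theorem \cite{DMP}. Recently $\Sine$ has been characterized by its loop equations \cite{BH} and by its Gibbs property \cite{Assiotis,CL}; these theorems reduce universality to estimates that must be supplied for each model. Johnston \cite{Johnston} showed that convexity alone gives tail bounds for the normalized spacings, but identified their limiting law through the $C^4$ theory.

Our aim is to show that convexity alone determines the law itself, for all $\beta>0$, at every label and every energy of the bulk, and with an error bound uniform in $V$. To our knowledge no such result has been published. The main step compares $x_{i+r}$ with the level $y_i$ of a second copy of the same ensemble. When both copies are driven by the same noise, $x_{i+r}-y_i$ is a positive solution of a discrete parabolic equation, and one integral inequality forces it to be nearly independent of $i$. The tools are classical. Coupling by a common noise was used for gradient fields by Funaki and Spohn \cite{FS}, and for Dyson's Brownian motion in Ref.~\cite{BEYY}. Spacing statistics were linked to parabolic regularity in Ref.~\cite{EY}, and the logarithmic test function is Moser's \cite{Moser}. The passage to fixed energy uses a Mermin--Wagner argument \cite{FP}, applied to the logarithmic gas in Ref.~\cite{CL}.

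Section II defines the class of potentials and states the theorem. Sections III and IV give a priori bounds on the spacings and on the density of levels. The shift of labels is treated in Section V, and universality is proved in Section VI. Section VII extends the result towards the edges and to some nonconvex potentials, and bounds the error from below. Section VIII is a summary, and the Appendix proves rigidity of the spectrum.

\section{Convex confinement potentials and formulation of the result}

By a \emph{convex confinement} we mean a lower semicontinuous convex function $V:\mathbb R\to(-\infty,+\infty]$ that is finite on some interval and tends to $+\infty$ as $|x|\to\infty$. Examples are all Freud potentials of Ref.~\cite{FKY}, $|x|$, $\exp(x^2)$, piecewise linear wells, and any of these with hard walls added.

Let $\mu$ be the measure of mass $n$ that minimizes $\int V\,d\mu-\frac12\iint\ln|x-y|\,d\mu\,d\mu$. It is unique, has no atoms, and is supported on an interval, where it solves the mean-field equation \cite{ST}. Define the classical positions, the classical spacings and the actual spacings by
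\[
\mu((-\infty,\Gamma_i])=i,\qquad d_i=\Gamma_{i+1}-\Gamma_i,\qquad g_i=x_{i+1}-x_i .
\]
Averages are written $\av{\cdot}$, and $\|\cdot\|_p$ is the $L^p$ norm. Let $\Pi$ denote the average over the spacings $(g_j)_{j\in\mathbb Z}$ of the unit-density $\Sine$ process seen from one of its points (the Palm law). A \emph{test function} is a function with $|f|\le1$ and $|f(s)-f(s')|\le\sum_j|s_j-s_j'|$. Its arguments will be logarithms of spacings.

\medskip\noindent
\textbf{Theorem.} \emph{Fix $\beta>0$ and $0<\delta<1/2$. There are $C$ and $n_0$, depending only on $\beta$ and $\delta$, such that the following holds for all $n\ge n_0$, all convex confinements $V$, all $\delta n\le k\le(1-\delta)n$ and all $q\ge1$.}

(A) \emph{Fixed label. One has $|\av{g_k}/d_k-1|\le C(\ln n)^{-1/5}$, and for every test function}
\begin{equation}
\Bigl|\Bigl\langle f\Bigl(\ln\frac{g_k}{d_k},\dots,\ln\frac{g_{k+q-1}}{d_k}\Bigr)\Bigr\rangle-\Pi(f)\Bigr|\le\frac{Cq}{(\ln n)^{1/9}} . \label{A}
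\end{equation}

(B) \emph{Fixed energy. For $E\in[\Gamma_k,\Gamma_{k+1}]$ define $J$ by $x_J\le E<x_{J+1}$, and put}
\[
Y(E)=\Bigl(\frac{E-x_J}{g_J};\ \ln\frac{g_{J-q}}{d_k},\dots,\ln\frac{g_{J+q}}{d_k}\Bigr).
\]
\emph{If $f(\omega;s)$ is a Borel function that is a test function of $s$ for each $\omega$, then}
\begin{equation}
\Bigl|\av{f(Y(E))}-\Pi\Bigl(g_0\int_0^1f(\omega;\ln g_{-q},\dots,\ln g_q)\,d\omega\Bigr)\Bigr|\le\frac{Cq}{(\ln n)^{1/9}} . \label{B}
\end{equation}
\emph{Along any sequence of such $V,k,E$ with $n\to\infty$, the points $(x_i-E)/d_k$ converge in law to $\Sine$. Their correlation functions of every order converge against continuous functions of compact support.}
\medskip

We set $f=0$ if a required label does not exist. Both bounds are trivial for $q>(\ln n)^{1/9}$, so we assume the opposite. Throughout,
\[
\eps=1/\ln n,\qquad\lambda=\ln\ln n,\qquad\kappa=\lambda\eps^{1/4}.
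\]
The symbols $\lesssim$, $\asymp$, $O(\cdot)$, $c$, $C$ involve constants that depend only on $\beta$, $\delta$ and fixed exponents, and $n$ is large in terms of these.

Since no constant depends on $V$, \emph{we may assume that $V$ is smooth and that $V''$ lies between two positive constants}. Indeed, let $M_\nu(x)=\inf_y[V(y)+\nu(x-y)^2/2]$, which increases to $V$ as $\nu\to\infty$. Smooth $M_\nu$ with an even kernel supported in $[-1/\nu,1/\nu]$ and add $x^2/\nu$. The result $V_\nu$ has the stated properties, and $M_\nu\le V_\nu\le V+(1+x^2)/\nu$. At fixed $n$ the densities (\ref{P}) converge in $L^1$, together with their moments, by dominated convergence. The same two inequalities and lower semicontinuity of the energy show that the measures $\mu$ for $V_\nu$ are tight and that each limit point minimizes the energy for $V$. Hence the $\Gamma_i$ with $0<i<n$ converge, and the estimates pass to the limit.

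\section{Spacings in a convex ensemble}

The Hessian form of $H$ satisfies
\begin{equation}
\mathcal Q(\xi)\ge\sum_{i<j}\frac{(\xi_j-\xi_i)^2}{(x_j-x_i)^2}. \label{hess}
\end{equation}
By Pr\'ekopa's theorem every linear function of the levels has a log-concave law \cite{BL}. Such a variable has exponential tails on the scale of its standard deviation. If it lies in an interval of length $L$ with probability at least $1/2$, its mean is within $O(L)$ of that interval.

\subsection{Comparison with the gamma law}

Let $a=x_j-x_i$ and $\ell=j-i\ge1$. Keep in Eq.~(\ref{hess}) the pair $(i,j)$ and the pairs $(i,l)$, $(l,j)$ with $i<l<j$. The Cauchy--Schwarz inequality gives $\mathcal Q(\xi)\ge\ell(\xi_j-\xi_i)^2/a^2$, so $H+\ell\ln a$ is convex. The density of $a$ is therefore $t^{\beta\ell}$ times a log-concave function.

Compare it with the gamma density of shape $\beta\ell+1$ and the same mean. The ratio of the two is log-concave, so their difference has at most the sign pattern $-,+,-$. As the masses and means agree, every convex function has a smaller average under the law of $a$. (The comparison of a single spacing with the exponential law is in Ref.~\cite{Johnston}, which also reports the factor $t^\beta$ for the limiting spacing.) In particular,
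\begin{equation}
\begin{gathered}
\av{a^p}\lesssim\av a^p\quad(p>-1-\beta\ell),\qquad\av{a^{-1}}\le(1+1/\beta)/\av a,\\
\Prob(a\le\av a/2)\le e^{-c\ell},\qquad\Prob(a>t\av a)\lesssim e^{-ct}.
\end{gathered}\label{gamma}
\end{equation}

\subsection{Concentration}

The Brascamp--Lieb inequality \cite{BL} states that $\operatorname{Var}A\le\beta^{-1}\av{\sup_\xi(\xi\cdot\nabla A)^2/\mathcal Q(\xi)}$. Keeping only neighbouring pairs in Eq.~(\ref{hess}), we see that the variables $\ln g_i$ obey a Poincar\'e inequality with constant $1/\beta$. By the Gromov--Milman theorem \cite{GM}, a function $A$ of the spacings satisfies
\begin{equation}
\Prob(|A-\av A|>ts)\lesssim e^{-ct}\qquad\text{if}\quad\sum_i(\partial A/\partial\ln g_i)^2\le s^2 . \label{conc}
\end{equation}

Next take two disjoint sets of labels in $[i,j]$, of sizes $N$ and $N'$, and keep the pairs that join them. The difference of their centres of mass then has variance at most $\av{(x_j-x_i)^2}/(\beta NN')$. Any interval of labels can be cut into $O(\ln(2+\ell))$ consecutive blocks, with neighbours of comparable size and a single label at each end. Adding standard deviations along this chain gives
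\begin{equation}
\|x_j-x_i-\av{x_j-x_i}\|_2\lesssim\ln(2+\ell)\qquad\text{if }\av{g_l}\lesssim1\text{ for }i\le l<j. \label{logfl}
\end{equation}

\subsection{A crude lower bound}

Consider an ensemble of $N$ levels. Integration by parts gives $\av{V'(x_i)}=\sum_{j\ne i}\av{(x_i-x_j)^{-1}}$, and hence
\[
\Phi_i:=\sum_{j\le i<l}\av{(x_l-x_j)^{-1}}=\sum_{l>i}\av{V'(x_l)},\qquad0\le i\le N .
\]
The sequence $\Phi_i$ is nonnegative and concave, so $\Phi_i\ge N^{-1}\max\Phi$ for $0<i<N$. By Eq.~(\ref{gamma}),
\[
\sum_i\av{g_i}\Phi_i=\sum_{j<l}\av{x_l-x_j}\av{(x_l-x_j)^{-1}}\lesssim N^2 .
\]
Since $1/\av{g_i}\le\av{1/g_i}\le\max\Phi$, we obtain
\begin{equation}
\av{g_i}\gtrsim N^{-3}\av{x_N-x_1}. \label{crude}
\end{equation}
By approximation this holds for every convex confinement. When all other levels are frozen, $N$ consecutive levels again form an ensemble with a convex confinement. Thus Eq.~(\ref{crude}) holds in any window of $N$ consecutive labels.

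\section{Density of levels and rigidity of the spectrum}

\subsection{Mean-field density}

After an affine change of variable the support of $\mu$ is $[-1,1]$. Its density is given by the classical formula \cite{ST}
\[
\rho(x)=\frac{\sqrt{1-x^2}}{\pi^2}\int_{-1}^1\frac{V'(y)-V'(x)}{y-x}\frac{dy}{\sqrt{1-y^2}}=\int_{-1}^1G(x,t)\,d\sigma(t).
\]
Here $d\sigma=\pi^{-2}V''dt\ge0$ and, with $x=\cos\theta$, $t=\cos\theta'$,
\[
G=\ln\frac{1-xt+\sqrt{(1-x^2)(1-t^2)}}{|x-t|}=\frac12\ln\Bigl(1+\frac{\sin\theta\sin\theta'}{\sin^2\frac{\theta-\theta'}2}\Bigr).
\]
Integration over $x$ gives $n=\pi\int\sin\theta'\,d\sigma$. We have $G\ge\frac14\sin\theta\sin\theta'$. Treating the cases $\sin\theta\le2\sin\theta'$ and $\sin\theta>2\sin\theta'$ separately, we also have $G\sin\theta\lesssim\sin\theta'\ln(2\pi/|\theta-\theta'|)$. Consequently
\begin{equation}
\rho(x)\gtrsim n\sqrt{1-x^2},\qquad\mu(I)\lesssim n|I|^{1/3}\quad\text{for every interval }I. \label{holder}
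\end{equation}

It follows that $\Gamma_k$ lies at distance at least $4c_0$ from $\pm1$, where $c_0\le1/8$ depends only on $\delta$. Let $\sigma_0$ be the part of $\sigma$ within $2c_0$ of $\Gamma_k$; its mass is $O(n)$. For $|x-\Gamma_k|\le c_0$ the formulas for $G$ give
\[
\rho(x)=\int\ln\frac1{|x-t|}\,d\sigma_0(t)+\rho_1(x),\qquad|\rho_1|+|\rho_1'|\lesssim n .
\]
The average of $-\ln|x-t|$ over $x\in I$ is $-\ln(|I|+\operatorname{dist}(t,I))+O(1)$. Put $\rho_I=\mu(I)/|I|$ and
\[
\rho_*=n+\int\ln\frac1{n^{-1}+|t-\Gamma_k|}\,d\sigma_0(t),\qquad n\le\rho_*\lesssim n\ln n,
\]
and let $I_*$ be the interval of radius $n^{-1/4}$ around $\Gamma_k$. Comparing the logarithms, and using $\rho\gtrsim n$, we find:

(i) $\sigma(I_*)\lesssim\eps\rho_*$, because the integrand in $\rho_*$ is positive and is of order $\ln n$ on $I_*$.

(ii) $\rho_I\asymp\rho_*$ for $I\subset I_*$ with $|I|\ge n^{-2}$, and $\rho_I\lesssim\rho_*$ for every $I$ centred at $\Gamma_k$ with $|I|\ge n^{-2}$.

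(iii) If $I\subset I'$ lie within $n^{-1/2}$ of $\Gamma_k$, then $|\rho_I-\rho_{I'}|\lesssim\eps\rho_*\ln(2|I'|/|I|)$. Indeed, $t\in I_*$ contributes $O(\sigma(I_*)\ln(2|I'|/|I|))$, while the remaining $t$ and $\rho_1$ contribute $O(n^{3/4})$.

Statement (i) is the essential gain from convexity. A large increment of $V'$ produces a density that is larger still by a factor $\ln n$.

\emph{From now on labels are counted from $k$ and lengths are measured in units of $d_k$}, so that $d_0=1$. Put $K_0=\lfloor n^{2/3}\rfloor$. By (ii), an interval of original length $n^{-2}$ in $I_*$ has mass less than one, so (ii) applies to the intervals $[\Gamma_i,\Gamma_{i+1}]$. Statements (i)--(iii) become
\begin{equation}
\begin{gathered}
d_i\asymp1\quad(|i|\le K_0),\qquad|\Gamma_i-\Gamma_0|\gtrsim|i|\quad(\text{all }i),\\
d_i=1+O(\eps\ln(2+|i|))\quad(|i|\le n^{1/4}),\qquad V'(\Gamma_{K_0})-V'(\Gamma_{-K_0})\lesssim\eps .
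\end{gathered}\label{eq}
\end{equation}

\subsection{Rigidity}

The Appendix proves the following. For each fixed $D\ge20$ there is an integer $\Lambda\asymp\ln^2n$ such that the event
\begin{equation}
\Omega=\{\Gamma_{i-\Lambda}\le x_i\le\Gamma_{i+\Lambda}\ \text{whenever these are defined}\} \label{rig}
\end{equation}
has probability at least $1-n^{-D}$. Moreover $\|V(x_i)\|_p\lesssim n$ for all $i$, once a suitable constant is added to $V$.

Write $\gamma_i=\av{x_i}$ and $K_1=\lfloor n^{3/5}\rfloor$. Log-concavity and Eqs.~(\ref{eq}), (\ref{rig}) give
\begin{equation}
\begin{gathered}
\gamma_i=\Gamma_i+O(\Lambda)\qquad(|i|\le K_0/2),\\
\gamma_j-\gamma_i\gtrsim j-i\qquad(j-i\ge\Lambda^2,\ \min(|i|,|j|)\le K_1).
\end{gathered}\label{means}
\end{equation}
Equation (\ref{crude}) with $N=\Lambda^2+1$ then gives $\av{g_i}\gtrsim\Lambda^{-4}$ for $|i|\le K_1$. We also have
\begin{equation}
\|V'(x_{K_1})-V'(x_{-K_1})\|_2\lesssim\eps . \label{flux}
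\end{equation}
On $\Omega$ this follows from Eq.~(\ref{eq}). Off $\Omega$, note that $V'(x_i)$ lies between the difference quotients of $V$ from $x_i$ to $x_{i\pm\Lambda^2}$. By Eqs.~(\ref{gamma}) and (\ref{means}) these have $L^4$ norm $O(n)$, so the complement of $\Omega$ contributes $O(n^{-4})$.

\subsection{A logarithmic cutoff}

Let $\varphi_i=1$ for $|i|\le n^{1/4}$, let $\varphi_i=0$ for $|i|\ge n^{1/2}$, and interpolate linearly in $\ln|i|$. The slope in $\ln|i|$ is $4\eps$, so each of the $O(\ln n)$ dyadic scales contributes $O(\eps^2)$ to the sum $\sum_{i<j}(\varphi_i-\varphi_j)^2/(j-i)^2$, which is therefore $O(\eps)$. We claim that, for $0\le r\le n^{1/5}$,
\begin{equation}
\sum_{i<j}\av{\min(z_{ij},z_{ij}^2)}\lesssim\eps,\qquad z_{ij}=\frac{|\varphi_i-\varphi_j|}{x_{j+r}-x_{i+r}} . \label{cap}
\end{equation}
For $j-i\ge\Lambda^2$, Eqs.~(\ref{gamma}) and (\ref{means}) give $\av{z_{ij}^2}\lesssim(\varphi_i-\varphi_j)^2/(j-i)^2$. For the other pairs use $\min(z,z^2)\le z^p$ with $p=\min(2,1+\beta/2)$. There $\av{(x_{j+r}-x_{i+r})^{-p}}\lesssim\Lambda^{4p}$ and $\sum_i|\varphi_{i+\ell}-\varphi_i|^p\lesssim\ell^pn^{-(p-1)/4}$. These pairs contribute $O(\Lambda^Cn^{-(p-1)/4})$, which proves the claim.

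\section{Coupling of ensembles and shift of labels}

\subsection{Stationary coupling}

For every $\beta>0$ and Lipschitz $V'$, Dyson's equations
\[
dx_i=\Bigl[\sum_{j\ne i}\frac1{x_i-x_j}-V'(x_i)\Bigr]dt+\sqrt{2/\beta}\,dB_i
\]
have a unique strong ordered solution \cite{CepaL}. This is the gradient diffusion of the convex function $H$, and it leaves Eq.~(\ref{P}) invariant \cite{ASZ}. As $H$ is uniformly convex, two solutions with the same noise approach each other exponentially. Starting in the remote past, we obtain a stationary solution that is a function of the noise.

Take two ensembles $x$ and $y$, possibly with different potentials and ranges of labels, and drive equal labels by the same $B_i$. The pair is stationary and the noise cancels in $v_i=x_i-y_i$. Let $I$ be an interval of common labels, and put $a_{ij}=x_j-x_i$, $b_{ij}=y_j-y_i$. For $i\in I$,
\[
\dot v_i=-\sum_{j\in I\setminus\{i\}}\frac{v_i-v_j}{a_{ij}b_{ij}}+R_i,\qquad R_i=\Xi(x_i)-\tilde\Xi(y_i),
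\]
where $\Xi(t)=\sum_{j\notin I}(t-x_j)^{-1}-V'(t)$ and $\tilde\Xi$ is the same expression for $y$. Let $\Theta$ be a $C^1$ function of $(v_i)_{i\in I}$ whose derivatives $h_i=\partial\Theta/\partial v_i$ grow at most linearly. The average of $d\Theta/dt$ vanishes, so
\begin{equation}
\Bigl\langle\sum_{i<j\in I}\mathcal T_{ij}\Bigr\rangle=\Bigl\langle\sum_{i\in I}h_iR_i\Bigr\rangle,\qquad\mathcal T_{ij}=\frac{(h_j-h_i)(v_j-v_i)}{a_{ij}b_{ij}} . \label{id}
\end{equation}
All terms are integrable, because $(v_j-v_i)/(a_{ij}b_{ij})=b_{ij}^{-1}-a_{ij}^{-1}$ belongs to $L^p$ for $p<1+\beta$.

\subsection{Coupling with a shifted copy}

Fix $1\le r\le n^{1/5}$. Let $y$ be a copy of our ensemble, and let the first system be the ensemble relabelled by $r$. Thus $v_i=x_{i+r}-y_i$ and $a_{ij}=x_{j+r}-x_{i+r}$. Let $I$ consist of all common labels. The extra levels of the first system lie to the left and those of the second to the right. Both give positive contributions to $R_i$, so
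\[
R_i>V'(y_i)-V'(x_{i+r}).
\]

Choose first $h_i=\min(v_i,0)$. The left side of Eq.~(\ref{id}) is nonnegative, whereas $h_iR_i<0$ whenever $v_i<0$. Hence $v_i\ge0$ almost surely.

Now put $u_i=r+v_i\ge r$ and $\Theta=-\sum_i\varphi_i^2\ln u_i$, so that $h_i=-\varphi_i^2/u_i$. The right side of Eq.~(\ref{id}) is at most
\[
\frac1r\sum_i\varphi_i^2\av{V'(x_{i+r})-V'(x_i)}\le\av{V'(x_{K_1})-V'(x_{-K_1})}\lesssim\eps .
\]
On the left side,
\[
\mathcal T_{ij}=\frac1{a_{ij}b_{ij}}\Bigl[\frac{(\varphi_iu_j-\varphi_ju_i)^2}{u_iu_j}-(\varphi_i-\varphi_j)^2\Bigr].
\]
Writing instead $h_j-h_i=\varphi_i^2(u_i^{-1}-u_j^{-1})+(\varphi_i^2-\varphi_j^2)/u_j$, we get the second bound $\mathcal T_{ij}\ge-2|\varphi_i-\varphi_j||a_{ij}^{-1}-b_{ij}^{-1}|$. Together they give $\mathcal T_{ij}\ge-2\min(z,z^2)$ with $z=|\varphi_i-\varphi_j|/\min(a_{ij},b_{ij})$. By Eq.~(\ref{cap}) the negative parts have total average $O(\eps)$. Keeping the pairs with $\varphi_i=\varphi_j=1$, we arrive at the key estimate
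\begin{equation}
\sum_{-n^{1/4}\le i<j\le n^{1/4}}\av{D_{ij}}\lesssim\eps,\qquad D_{ij}=\frac{(a_{ij}-b_{ij})^2}{a_{ij}b_{ij}u_iu_j}. \label{key}
\end{equation}
About $u_i$ we shall need only its mean, $\av{u_i}=r+\gamma_{i+r}-\gamma_i$. We drop the indices on $a$, $b$, $D$. Since $|a-b|\le|a-b|^{1/2}(a+b)^{1/2}$ and $|\ln(a/b)|\le|a-b|/\sqrt{ab}$, H\"older's inequality with exponents $4,2,4$ gives
\begin{align}
\av{|a-b|}&\le\av D^{1/4}\av{u_i+u_j}^{1/2}\|a+b\|_4, \label{h1}\\
\av{|\ln(a/b)|}&\le\av D^{1/4}\av{u_i+u_j}^{1/2}\|\ln(a/b)\|_2^{1/2}. \label{h2}
\end{align}

\subsection{Mean spacing}

For $r$ a power of two, define the smoothed mean spacing
\[
\tau_r(i)=r^{-2}\sum_{l=i}^{i+r-1}(\gamma_{l+r}-\gamma_l).
\]
Then $\tau_1(i)=\av{g_i}$ and
\begin{equation}
\tau_{2r}(i)=\tfrac14[\tau_r(i)+2\tau_r(i+r)+\tau_r(i+2r)]. \label{refine}
\end{equation}
At the scale $r_0\in[\Lambda^2,2\Lambda^2)$, Eqs.~(\ref{eq}) and (\ref{means}) give $\tau_{r_0}(i)=1+O(\lambda\eps)$ for $|i|\le2\Lambda^3$. We now descend through the dyadic scales.

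Suppose that $\tau_{2r}\le2$ on some range of labels. Each $\tau_{2r}(i)$ gives weight at least $1/(4r)$ to $2r$ consecutive mean spacings. So, after shortening the range by $O(r)$, any $4r$ consecutive spacings in it have mean total length $O(r)$. The quantity $r[\tau_r(i+r)-\tau_r(i)]$ is the average of $\av{v_j-v_l}=\av{a_{lj}-b_{lj}}$ over the $r^2$ pairs with $i\le l<i+r\le j<i+2r$. For these pairs $\av{u_l+u_j}\lesssim r$ and $\|a+b\|_4\lesssim r$. By Eq.~(\ref{key}) the average of $\av{D_{lj}}$ over them is $O(\eps/r^2)$. Equation (\ref{h1}) and concavity of the fourth root give
\[
|\tau_r(i+r)-\tau_r(i)|\lesssim r^{-1}(\eps/r^2)^{1/4}r^{1/2}r=\eps^{1/4}.
\]
By Eq.~(\ref{refine}), $\tau_r(i)=\tau_{2r}(i)+O(\eps^{1/4})$. There are $O(\lambda)$ scales, so the bound $\tau\le2$ persists, and the range is shortened by $O(\Lambda^2)$ in all. Therefore
\begin{equation}
\av{g_i}=1+O(\kappa)\qquad(|i|\le\Lambda^3). \label{mean}
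\end{equation}
This proves the first assertion of (A). Applied with other centres and with $\delta/2$, it gives $\av{g_i}\asymp d_i\asymp1$ for $|i|\le K_0$. The restriction $j-i\ge\Lambda^2$ in Eq.~(\ref{means}) can thus be dropped. By Eq.~(\ref{logfl}) and log-concavity,
\begin{equation}
\|x_j-x_i-(j-i)\|_p\lesssim\kappa|j-i|+\ln(2+|j-i|)\qquad(|i|,|j|\le\Lambda^3). \label{profile}
\end{equation}

\subsection{Distribution of spacings}

Let $\mathbf s_i=(\ln g_i,\dots,\ln g_{i+q-1})$, and let $\mathcal W$ be the Kantorovich distance between laws on $\mathbb R^q$ with the $\ell^1$ norm. Apply Eq.~(\ref{h2}) to neighbouring labels. We have $\av{D}\lesssim\eps$, $\av{u_i}\lesssim r$, and $\|\ln(a/b)\|_2\lesssim1$ by Eq.~(\ref{gamma}). Hence
\begin{equation}
\mathcal W(\mathbf s_i,\mathbf s_{i+r})\lesssim q\,r^{1/2}\eps^{1/4}\qquad(|i|,r,q\le\Lambda^2). \label{shift}
\end{equation}
A single label may therefore be replaced by an average over labels.

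\section{Universal eigenvalue correlations}

\subsection{Spacings at a fixed label}

Let $y$ now be any other convex ensemble with at least $n$ levels, centred at a label in its own bulk and measured in its own unit. Its quantities carry a tilde. It obeys the estimates above with errors no larger, up to constants. Put $m=\lfloor1/\kappa\rfloor$ and $I=[-m^2,m^2]$. Let $\chi_i=1$ for $|i|\le m$, $\chi_i=0$ for $|i|\ge2m$, with linear interpolation. Take
\[
\Theta=\tfrac12\sum_i\chi_iw_i^2,\qquad w_i=v_i-\sum_j\chi_jv_j\Big/\sum_j\chi_j .
\]
Then $h_i=\chi_iw_i$ and $\sum_ih_i=0$. By Eq.~(\ref{profile}), $\|w_i\|_p\lesssim\lambda$ for $|i|\le2m$, and $\|a_{ij}-b_{ij}\|_p\lesssim\kappa\ell+\lambda$ on $I$, where $\ell=j-i$.

Consider the right side of Eq.~(\ref{id}). The function $\Xi$ decreases on $[x_{-2m},x_{2m}]$, and
\[
\Xi(x_{-2m})-\Xi(x_{2m})=\sum_{j\notin I}\frac{x_{2m}-x_{-2m}}{(x_j-x_{2m})(x_j-x_{-2m})}+V'(x_{2m})-V'(x_{-2m}).
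\]
By Eqs.~(\ref{gamma}), (\ref{means}) and (\ref{flux}), this has $L^2$ norm $O(m^{-1}+\eps)$. The same holds for $\tilde\Xi$. Because $\sum h_i=0$, only these oscillations matter, and the right side is $O(m\lambda(m^{-1}+\eps))=O(\lambda)$.

On the left side let $i^*$ be that one of $i,j$ at which $\chi$ is larger. Then
\[
\mathcal T_{ij}=\min(\chi_i,\chi_j)\frac{(a_{ij}-b_{ij})^2}{a_{ij}b_{ij}}+(\chi_j-\chi_i)\,w_{i^*}\frac{a_{ij}-b_{ij}}{a_{ij}b_{ij}} .
\]
The second term vanishes unless $|i^*|<2m$. Its mean absolute value is
\[
\lesssim\min(1,\ell/m)\,\lambda\,(\kappa\ell+\lambda)\,\ell^{-2}.
\]
For $\ell$ above a constant depending on $\beta$, this follows from H\"older's inequality and the negative moments in Eq.~(\ref{gamma}). For the other $\ell$, use $|a-b|/(ab)\le a^{-1}+b^{-1}$ in $L^{1+\beta/2}$. Summation over $|i^*|<2m$ and $\ell\le2m^2$ gives $O(\lambda^3)$. Retaining only neighbouring pairs in the first term, we obtain
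\begin{equation}
\sum_{0\le i<m}\av{\ln^2(g_i/\tilde g_i)}\lesssim\lambda^3 . \label{avg}
\end{equation}

For $q\le m/2$, the average of $\mathcal W(\mathbf s_i,\tilde{\mathbf s}_i)$ over $0\le i\le m/2$ is thus $O(q(\lambda^3/m)^{1/2})$. Applying Eq.~(\ref{shift}) to both ensembles yields
\begin{equation}
\mathcal W(\mathbf s_0,\tilde{\mathbf s}_0)\lesssim q\bigl[(\lambda^3/m)^{1/2}+m^{1/2}\eps^{1/4}\bigr]\lesssim q\lambda^2\eps^{1/8}. \label{cauchy}
\end{equation}
The laws of $\mathbf s_0$ therefore form a Cauchy family as $n\to\infty$, and their limit does not depend on the potentials or the labels. The limits for different $q$ are consistent, and by Eq.~(\ref{shift}) they define a stationary sequence of positive spacings. Call its law $\Pi'$. It has mean spacing one and inherits the tail bounds of Eq.~(\ref{gamma}). Letting the size of $y$ tend to infinity in Eq.~(\ref{cauchy}) proves Eq.~(\ref{A}) with $\Pi'$ in place of $\Pi$, and with the slightly better error $q\lambda^2\eps^{1/8}$. We identify $\Pi'$ below.

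\subsection{Spectrum at a fixed energy}

Let $T=\lfloor\eps^{-1/3}\rfloor$. We first show that the energy can be moved by $T$ at small cost. For $0\le t\le T$, the Hellinger affinity between the laws of $x+t\varphi$ and $x-t\varphi$ is $\av{e^{-\beta S/2}}$, where
\[
S=H(x+t\varphi)+H(x-t\varphi)-2H(x)\in[0,\infty].
\]
The logarithmic part of $S$ is $-\sum_{i<j}\ln(1-t^2z_{ij}^2)$, with $z_{ij}$ as in Eq.~(\ref{cap}) for $r=0$. A term is read as $+\infty$ if $tz_{ij}\ge1$. The minimum of this part and $1$ is $\lesssim T^2\sum\min(z_{ij},z_{ij}^2)$, whose average is $O(T^2\eps)$.

The potential part of $S$ is at most $T\int N(s)V''(s)\,ds$, where $N(s)$ counts the levels with $|i|\le n^{1/2}$ in $[s-T,s+T]$. On $\Omega$ only $s\in[\Gamma_{-K_0},\Gamma_{K_0}]$ contribute. For each such $s$ only a deterministic set of $O(\Lambda)$ labels can be counted. If $C$ is large, Eq.~(\ref{gamma}) shows that $\lceil CT\rceil$ consecutive spacings among these have total length at most $2T$ with probability at most $e^{-cT}$. Hence $\av{N(s)1_\Omega}\lesssim T+\Lambda^2e^{-cT}\lesssim T$. By Eq.~(\ref{eq}) this part also has average $O(T^2\eps)$ on $\Omega$.

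Thus $1-\av{e^{-\beta S/2}}\lesssim\av{\min(1,S)}\lesssim T^2\eps$, and the two laws differ in total variation by $O(T\eps^{1/2})=O(\eps^{1/6})$. The displacement is a rigid translation on the labels $|i|\le n^{1/4}$, which on $\Omega$ determine $Y(E+t)$. Therefore
\begin{equation}
\av{f(Y(E))}=\Bigl\langle\frac1T\int_0^Tf(Y(E+t))\,dt\Bigr\rangle+O(\eps^{1/6}). \label{trans}
\end{equation}

Next we convert this integral into a sum over labels. Put $B=C_1\lambda$ with a large constant $C_1$, and
\[
F_j=\min(g_j,B)\int_0^1f(\omega;\ln g_{j-q},\dots,\ln g_{j+q})\,d\omega,\qquad A_i=\frac1T\sum_{j=i}^{i+T-1}F_j .
\]
The function $F_j$ is $2B$-Lipschitz in the logarithms of the spacings. We use Eq.~(\ref{cauchy}) centred at the label $j$, whose unit is $d_j=1+O(\lambda\eps)$. For $|i|\lesssim\Lambda$ it gives
\[
\av{A_i}=\Pi'\Bigl(g_0\int_0^1f\,d\omega\Bigr)+O(q\lambda^3\eps^{1/8}),
\]
the truncation at $B$ costing only $O(e^{-cB})$. Equation (\ref{conc}) applies to $A_i$ with $s\lesssim qBT^{-1/2}$.

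The label $J$ is random, but $|J|\lesssim\Lambda$ on $\Omega$. Since $\ln\Lambda\asymp\lambda$, we can take a union bound over all its possible values. By Eqs.~(\ref{gamma})--(\ref{logfl}) and (\ref{mean}), with probability $1-O(1/\Lambda)$ we have, simultaneously for all $|i|\lesssim\Lambda$,
\[
g_i\le B,\qquad|x_{i+T}-x_i-T|\lesssim\kappa T+\lambda^2,\qquad|A_i-\av{A_i}|\lesssim q\lambda^2T^{-1/2}.
\]
On this event and $\Omega$, the integral of $f(Y(\cdot))$ over $[x_J,x_{J+T}]$ equals $TA_J$. That interval differs from $[E,E+T]$ by a set of length $O(\kappa T+\lambda^2)$. Inserting this in Eq.~(\ref{trans}) proves Eq.~(\ref{B}) with $\Pi'$ in place of $\Pi$; the total error is $O(q\lambda^3\eps^{1/8})=O(q\eps^{1/9})$.

By the Palm inversion formula \cite{DVJ}, $\Pi'(g_0\int f\,d\omega)$ is the average of $f(Y(0))$ in the stationary unit-density point process whose Palm spacings have law $\Pi'$. As $q$ is arbitrary, the rescaled levels converge in law to this process, whatever the potentials. For quadratic $V$ and $E=0$ the limit is $\Sine$ \cite{VV}. Hence $\Pi'=\Pi$.

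\subsection{Correlation functions}

It remains to bound the moments of the number $N_L$ of levels within a fixed distance $L$ of $E$. Constants may now depend on $L$. If $N_L>2q$, then $g_{J+1}+\dots+g_{J+q}\le L$ or $g_{J-q}+\dots+g_{J-1}\le L$. For either sum $a$, the expression $\min(1,(1+\ln(L/a))_+)$ is a test function that majorizes the corresponding indicator. Equations (\ref{B}) and (\ref{gamma}) give
\[
\Prob(N_L>2q)\lesssim e^{-cq}+q\eps^{1/9}.
\]
We use this for $q\le C_2\lambda$. For larger $q$, a union bound over $O(\Lambda)$ labels gives $\Prob(N_L>2q,\ \Omega)\lesssim\Lambda e^{-cq}\le e^{-cq/2}$ if $C_2$ is large. Off $\Omega$ we have $N_L\le n$, and $D$ is at our disposal. All moments of $N_L$ are therefore bounded. Together with convergence in law, this gives convergence of the correlation functions and completes the proof of the Theorem.

\section{Extensions and accuracy of the result}

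\subsection{Levels near the edges and nonconvex potentials}

Ratios of spacings need no unit of length, and for them the Theorem can be localized. Let $W$ be any potential for which Eq.~(\ref{P}) is normalizable. We return to the original labels, take $2K<k\le n-2K$, and put $X=x_{k+2K}-x_{k-2K}$. Let $\mathcal C$ be the event that $W(x)+Kx^2/X^2$ is convex on $[x_{k-2K},x_{k+2K}]$. Then, for $K\ge2$ and every test function,
\begin{equation}
\Bigl|\Bigl\langle f\Bigl(\ln\frac{g_{k+1}}{g_k},\dots,\ln\frac{g_{k+q}}{g_{k+q-1}}\Bigr)\Bigr\rangle-\Pi(f)\Bigr|\le\frac{C_\beta\,q}{(\ln K)^{1/9}}+2\,[1-\Prob(\mathcal C)], \label{C}
\end{equation}
where $\Pi(f)$ is taken with the same ratios.

To see this, freeze the levels with $|j-k|>K$; they determine $\mathcal C$. The other $2K+1$ levels move between two walls in the potential $W(x)-\sum_{|j-k|>K}\ln|x-x_j|$. The $2K$ nearest frozen levels add at least $2K/X^2$ to its second derivative. On $\mathcal C$ it is thus a convex confinement, and (A) applied at the middle label gives Eq.~(\ref{C}).

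For convex $W$ the event $\mathcal C$ is certain, so the ratios are universal as soon as $\min(k,n-k)\to\infty$. The Erd\H{o}s potentials of Ref.~\cite{FKY} are convex outside a bounded interval, and Eq.~(\ref{C}) covers every growing window of levels that avoids it with high probability.

\subsection{The error cannot be a power of $n$}

Take $V=|x|$, $n$ even and $k=n/2$. Then
\[
\rho(x)=\frac2{\pi^2}\ln\frac{b_n+\sqrt{b_n^2-x^2}}{|x|},\qquad b_n=\frac{\pi n}2 .
\]
Count labels from $k$. For $1\le r\le\Lambda^3$, the ratio $r/\Gamma_r$ is proportional to $\ln n-\ln r+\lambda+O(1)$. In units of $d_k$, the averages of $d_i$ over the first $\Lambda^2$ and the first $\Lambda^3$ labels thus differ by an amount $\asymp\lambda\eps$. By Eq.~(\ref{means}) the same is true for $\av{g_i}$. So there is an $i\le\Lambda^3$ with $|\av{g_{i+1}}-\av{g_i}|\gtrsim\lambda\eps\Lambda^{-3}$.

Apply Eq.~(\ref{A}) at this label with $q=2$, to the test function $\min(g,B)/B$ of the first spacing and then of the second. The two values of $\Pi(f)$ agree by stationarity, and the truncation is negligible for $B=C_1\lambda$ with $C_1$ large. One of the two errors is therefore $\gtrsim\eps\Lambda^{-3}\asymp(\ln n)^{-7}$. The best uniform error in Eq.~(\ref{A}) lies between $c(\ln n)^{-7}$ and $C(\ln n)^{-1/9}$.

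\section{Conclusion}

We have shown that the local statistics in the bulk of the ensemble (\ref{P}) are of Wigner--Dyson form for every $\beta>0$ and every convex confinement, with or without hard edges. The statement holds at each single label and each single energy, including corners of the potential, where the mean-field density is infinite. The potential enters only through the classical spacing $d_k$, and the error bound does not involve it at all. Within the convex class, this removes the restriction to unitary symmetry and the symmetry, smoothness and growth conditions of Ref.~\cite{FKY}, as well as the smoothness required by the results for general $\beta$ \cite{BEY,EY,LSY,Shch,BFG}.

The result has limits. The exponent $1/9$ is not claimed to be optimal, and for smooth potentials the earlier methods give errors that are powers of $n$. Correlation functions are obtained in the weak sense rather than pointwise. Nonconvex potentials, which include some of the hard-edge models of Ref.~\cite{FKY}, are covered only through Eq.~(\ref{C}). The smoothed global correlations studied there are not treated here.

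\appendix*
\section{Rigidity of the spectrum}

The argument follows the discrepancy method of Blatt and Totik \cite{Blatt,Totik}, with Lagrange polynomials used for a random gas as by Ameur \cite{Ameur}. We use the original labels and the normalization in which $\mu$ is supported on $[-1,1]$.

Put $U(z)=\int\ln|z-y|\,d\mu(y)$. Add a constant to $V$ so that $\zeta=V-U$ vanishes on $[-1,1]$; it is nonnegative elsewhere. For $|x|>1$ we have $\zeta''\ge n/(1+|x|)^2$, and so $\zeta\gtrsim n|x|$ for $|x|\ge2$. By Eq.~(\ref{holder}), $U$ changes by $O(1)$ over a distance $n^{-3}$, and $|U(x)|\lesssim n\ln(2+|x|)\lesssim n+\zeta(x)$.

Regard the levels as unordered, and put $P(z)=\prod_j(z-x_j)$ and $P_i(z)=P(z)/(z-x_i)$. Let $M$ and $M_i$ be the maxima of $\ln|P|-U$ and $\ln|P_i|-U$ on $[-1,1]$. By the maximum principle they bound these functions in the whole plane. In particular $M\ge0$, and clearly $M\le M_i+\ln(1+|x_i|)$.

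Let $t$ be a point where $M_i$ is attained. Then $|P_i|\lesssim|P_i(t)|$ in the disc of radius $n^{-3}$ about $t$. By Cauchy's estimate, $|P_i|\ge|P_i(t)|/2$ within $cn^{-3}$ of $t$. Hence $\int|P_i|^\beta e^{-\beta V}dx\gtrsim n^{-3}e^{\beta M_i}$, and the density of $x_i$, given the other levels, is
\begin{equation}
\lesssim n^3\exp\beta\bigl[\ln|P_i(x)|-U(x)-M_i-\zeta(x)\bigr]\le n^3e^{-\beta\zeta(x)}. \label{cond}
\end{equation}
It follows that $\av{e^{\beta\zeta(x_i)/2}}\lesssim n^3$, whence $\|\max_i|V(x_i)|\|_p\lesssim n$. It also follows that, with probability at least $1-n^{-D}$,
\begin{equation}
|x_i|\le2,\qquad\ln|P'(x_i)|\ge U(x_i)+M-C\ln n\qquad\text{for all }i. \label{sep}
\end{equation}
We work on this event.

Let $Q(z)=\prod_{j=1}^{n-1}(z-\Gamma_j)$ and $\eta=n^{-4}$. The counting function of the zeros of $Q$ differs from that of $\mu$ by at most one. Integration by parts gives $|\ln|Q|-U|\lesssim\ln n$ on the set
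\[
\mathcal D=\{z:\ |z|\le6,\ \operatorname{dist}(z,[-2,2])\ge\eta\}.
\]
Since $|Q(x)|\le|Q(x+i\eta)|$, we also have $\ln|Q|\le U+C\ln n$ on $[-2,2]$. In Lagrange's formula
\[
\frac{Q(z)}{P(z)}=\sum_i\frac{Q(x_i)}{P'(x_i)}\,\frac1{z-x_i},
\]
each coefficient is at most $n^Ce^{-M}$ in modulus, by Eq.~(\ref{sep}). The coefficients add up to one, so $M\lesssim\ln n$. As $M\ge0$, the formula also gives $|Q/P|\le n^{C}$ on $\mathcal D$, with a larger $C$. Thus $\psi=\ln|P|-U$ satisfies $|\psi|\lesssim\ln n$ on $\mathcal D$. Since $\psi$ is harmonic outside $[-2,2]$, including at infinity, the same bound holds for $|z|\ge6$.

Consequently $|\nabla\psi|\lesssim\ln n/\operatorname{Im}z$ for $\operatorname{Im}z\ge2\eta$, and $|\nabla\psi|\lesssim\ln n/|z|^2$ for $|z|\ge7$. The conjugate function
\[
\psi^*(z)=\sum_j\arg(z-x_j)-\int\arg(z-y)\,d\mu(y)
\]
vanishes at infinity. Integrating its gradient along a vertical line gives $|\psi^*(x+2i\eta)|\lesssim\ln^2n$.

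Finally, $\pi^{-1}\arg(x+2i\eta-y)$ lies in $[0,1]$, and it differs from the indicator of $y>x$ by $O(1/n)$ when $|y-x|\ge n^{-3}$. An interval of length $O(n^{-3})$ has $\mu$-mass $O(1)$ by Eq.~(\ref{holder}). Therefore
\[
\sup_x\bigl|\#\{j:x_j\le x\}-\mu((-\infty,x])\bigr|\lesssim\ln^2n,
\]
which implies Eq.~(\ref{rig}).

\end{document}
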